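\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\rl}{\mathbb R}
\newcommand{\cx}{\mathbb C}
\newcommand{\bb}{\mathbb B}
\newcommand{\sph}{\mathbb S}
\newcommand{\nn}{\mathcal N}
\newcommand{\kk}{\mathcal K}
\newcommand{\ann}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\pre}{Re}

\begin{document}

\title[A complex hyperbolic Penrose inequality.]{A Penrose inequality for asymptotically complex hyperbolic manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

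\begin{abstract}
We prove a sharp Penrose inequality, with its equality case, for K\"ahler manifolds asymptotic to the complex hyperbolic space. We also show that their mass is given by a positive measure on the sphere at infinity. No spin or topological assumption is made, and any exponential rate of decay is allowed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper determines the least possible mass of an asymptotically complex hyperbolic K\"ahler manifold, under the usual scalar curvature bound, in terms of its K\"ahler class. This strengthens the positive mass theorem of D. Maerten and V. Minerbe \cite{MM}. We begin with some background.

An asymptotically Euclidean manifold with non-negative scalar curvature has non-negative mass, and only Euclidean space has mass zero \cite{SY,Wit}. A Penrose inequality replaces zero by an optimal bound, expressed through the size of suitable minimal submanifolds. In the K\"ahler case, Hein and LeBrun \cite{HL} found that these submanifolds are the components of a canonical divisor: the mass is a combination of their volumes and of the total scalar curvature (see \cite{Gho} for almost K\"ahler metrics). When the model is the real hyperbolic space, the mass is a linear functional. Its positivity was obtained with spinors \cite{CH}, and much later without them \cite{CD,HKLZ}.

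Our model is $\cx H^m$, $m\geq2$. We view it as the unit ball $\bb\subset\cx^m$ with the metric $g_0$ of holomorphic sectional curvature $-4$ and scalar curvature $-4m(m+1)$. Let $r$ be the distance to the origin, $S_R=\{r=R\}$ and $\ann_R=\{R\leq r\leq R+1\}$. A connected complete K\"ahler manifold $(M,g,J)$ is called \emph{asymptotically complex hyperbolic of order $a>0$} if:
\begin{enumerate}
\item[(i)] a biholomorphism $z$ maps the complement of a compact subset of $M$ onto the complement of a ball in $\bb$, the infinity of $M$ corresponding to $\partial\bb$;
\item[(ii)] in this chart, $e^{ar}(g-g_0)$ is bounded in $C^{1,\alpha}$.
\end{enumerate}
Let $\nn$ be the space of functions $u=A(z,1)/(1-|z|^2)$, where $A$ is a Hermitian quadratic form on $\cx^{m+1}$. Each of them has a boundary value $\hat u(\theta)=A(\theta,1)$ on $\sph^{2m-1}$. The mass $\mu_g(u)$ of \cite{MM} is the limit as $R\to\infty$ of
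\begin{equation}\label{massdef}
\mu_R(u)=-\frac14\int_{S_R}*\Big[(\Div g+d\tr g)\,u-\frac12\tr(g-g_0)\,du\Big],
\end{equation}
where all operations refer to $g_0$ and $(\Div g)_i=-\nabla^jg_{ij}$.

After the rigidity theorems of Herzlich \cite{Her} and Boualem--Herzlich \cite{BH}, the best result we know of is that of \cite{MM}, which we quote from the arXiv version. It assumes that $\scal_g\geq-4m(m+1)$, that $a>m+\frac12$, and that $M$ is spin ($m$ odd) or satisfies an integrality and spin$^c$ condition ($m$ even). It states that $\mu_g$ is non-negative on the squared norms of certain Killing spinors, and vanishes identically only for $\cx H^m$.

We say that the mass is \emph{finite} if $e^{2R}\int_{\ann_R}|\tr(g-g_0)|\,d\vol_{g_0}$ stays bounded as $R\to\infty$. We say that a function $F(R)$ tends to $c$ \emph{in the mean} if $\int F(R+\rho)\eta(\rho)\,d\rho\to c\int\eta$ for every $\eta\in C^\infty_c(\rl)$. The round probability measure on $\sph^{2m-1}$ is denoted by $d\theta$.

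\begin{mainthm}\label{thmA}
Let $(M,g,J)$ be asymptotically complex hyperbolic of any order $a>0$, with $\scal_g\geq-4m(m+1)$.
\begin{enumerate}
\item If the mass is finite, there is a finite measure $\nu_g\geq0$ on $\sph^{2m-1}$ such that, for all $u\in\nn$,
$$
\mu_R(u)\longrightarrow\mu_g(u):=\int\hat u\,d\nu_g
$$
in the mean, and in the usual sense when $a>m+\frac12$. Otherwise $\limsup\mu_R(u)=+\infty$ for some positive $u\in\nn$. Finiteness and the $PU(m,1)$-orbit of $\mu_g$ do not depend on the chart.
\item If $M$ is not $\cx H^m$, there is a constant $c>0$ such that, for large $R$,
$$
\inf_{S_R}\tr(g-g_0)\geq c\,e^{-(2m+2)R},\qquad\sup_{S_R}|g-g_0|\geq c\,e^{-2mR},
$$
and $\nu_g\geq c\,d\theta$ if the mass is finite.
\end{enumerate}
\end{mainthm}

Thus $\mu_g(u)\geq0$ whenever $\hat u\geq0$, and equality for a single such $u$ with $\hat u\neq0$ forces $M=\cx H^m$. Rigidity also holds as soon as $g-g_0=o(e^{-2mr})$. The appendix shows that this cone of functions and this rate are both optimal.

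To state the Penrose inequality, set $u_o=\sinh^2d(o,\cdot)+\frac m{m+1}\in\nn$ for $o\in\bb$, and define the number
$$
\mathfrak m(g)=\inf_{o\in\bb}\mu_g(u_o),
$$
with $\mathfrak m(g)=+\infty$ if the mass is not finite. It is independent of the chart. The form $dz_1\wedge\dots\wedge dz_m$ extends to $M$ and vanishes along a compact divisor $D=\sum n_jD_j$. The class of the K\"ahler form $\Omega=g(J\cdot,\cdot)$ lifts uniquely to compactly supported cohomology, and we will see that
$$
[\Omega]^m=-(\pi b)^m
$$
for some $b\geq0$, which is zero only if $M$ is biholomorphic to $\bb$. If $M$ is the blow-up of $\bb$ at one point, $\pi b$ is the area of a line in the exceptional divisor. For each $b>0$, this blow-up carries a $U(m)$-invariant metric $g_b$ with scalar curvature $-4m(m+1)$. These metrics play the role of the Schwarzschild family.

\begin{mainthm}\label{thmB}
Under the assumptions of Theorem \ref{thmA}, and with $\kappa=\frac{\pi^m}{(m-1)!}$,
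\begin{equation}\label{penrose1}
\begin{split}
\mathfrak m(g)\geq{}&\frac m{m+1}\Big(\frac14\int_M\big(\scal_g+4m(m+1)\big)\,d\vol_g+\pi\sum_jn_j\vol(D_j)\Big)\\
&+\kappa\big(2(m-1)b^m+mb^{m+1}\big).
\end{split}
\end{equation}
Moreover,
\begin{equation}\label{penrose2}
\mathfrak m(g)\geq\kappa\Big(\frac{m(m-1)}{m+1}\,b^{m-1}+2(m-1)\,b^m+m\,b^{m+1}\Big),
\end{equation}
and equality holds in \eqref{penrose2} if and only if $(M,g,J)$ is $\cx H^m$ or the one-point blow-up of $\bb$ with the metric $g_b$.
\end{mainthm}

No spinors are used. As in \cite{HL}, we start by mapping $M$ holomorphically onto the model. Theorem \ref{thmA} then comes from the computation behind the Schwarz lemma for volume forms \cite{Yau}. Its pointwise part is akin to the one-dimensional boundary Schwarz lemma of \cite{BKR}. Averaged mass integrals and distributional mass aspects appear in the real hyperbolic case in \cite{GS}.

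The first line of \eqref{penrose1} is, up to a factor, the expression that gives the mass in \cite{HL}. Here the scalar curvature enters the mass with a non-constant weight. For a circle-invariant metric this weight is a moment map, and the main problem is to find a positive substitute when there is no symmetry. We use the initial velocity of long geodesics in the space of K\"ahler metrics of a compactification of $M$. The main external tools are the convexity of the K-energy, due to Berman and Berndtsson \cite{BB}, and the multiplicity inequality of de Fernex, Ein and Musta\c t\u a \cite{dFEM}. Estimating scalar curvature integrals by the slope of the K-energy along a degeneration is an idea from the compact theory \cite{Don,Che2}. Our choice of endpoints for the geodesics was suggested by the paths with controlled entropy of \cite{BJ} and by the study of envelopes in \cite{BeBo}.

Section 1 describes the complex structure of $M$, and Section 2 proves Theorem \ref{thmA}. Section 3 contains the key estimate, for metrics equal to $g_0$ near infinity. Section 4 deduces Theorem \ref{thmB} by approximation. The metrics $g_b$ are studied in the appendix.

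\section{The complex geometric setting.}

\subsection{The model.}

We write $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\omega=\Omega/\pi$, so that $\omega^m=\frac m\kappa\,d\vol_g$. We set
$$
\Box=\tr_\omega dd^c=\tfrac14\Delta_g,\qquad\sigma=\sigma(\omega)=\tfrac14\scal_g+m(m+1).
$$
The Ricci form $\ric\omega=-dd^c\log\omega^m$ has trace $\frac14\scal_g$. For the model, $\omega_0=dd^c\Phi_0$ with $\Phi_0=-\log(1-|z|^2)$. With $x=\sinh^2r=|z|^2/(1-|z|^2)$, we have $\omega_0^m=d(x^m)\,d\theta$, and radial functions satisfy
$$
\Box_0v=x^{1-m}\partial_x\big(x^m(1+x)\partial_xv\big).
$$
Let $L=\Box_0-(m+1)$. Then $Lu_o=0$. The functions $\cosh^2d(o,\cdot)$ span $\nn$, so $\nn=\rl\oplus\nn_0$ with $\nn_0=\nn\cap\ker L$. The $U(m)$-average of $u\in\nn_0$ is a multiple of $u_0=x+\frac m{m+1}$, whence
\begin{equation}\label{mean}
\int\hat u\,d\theta=\frac{m+1}m\,u(0)\qquad(u\in\nn_0).
\end{equation}

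Let $Z=\sum z_j\partial_{z_j}$. If a K\"ahler potential $\Lambda$ depends only on $\log|z|^2$, let $y=Z\Lambda$ and $\Theta(y)$ be its first and second derivatives in this variable. Then (see \cite{HS})
\begin{equation}\label{radial}
(dd^c\Lambda)^m=d(y^m)\,d\theta,\qquad y^{m-1}\sigma=P''(y),\qquad P=y^{m+1}+y^m-y^{m-1}\Theta.
\end{equation}

We fix smooth cut-off functions $\chi_\rho=\chi(r-\rho)$ with values in $[0,1]$, equal to $1$ for $r\leq\rho$ and to $0$ for $r\geq\rho+1$. Norms refer to $g_0$. We use the weighted H\"older and Sobolev spaces $C^{k,\alpha}_\delta=(\cosh r)^{-\delta}C^{k,\alpha}$ and $H^k_\gamma=(\cosh r)^{-\gamma}H^k$. The space $C^{-1,\alpha}_\delta$ consists of the distributions $v+\Div Y$ with $v,Y\in C^{0,\alpha}_\delta$. Both $\Box_0$ and $L$ are isomorphisms
\begin{equation}\label{iso}
\begin{aligned}
C^{k+2,\alpha}_\delta&\longrightarrow C^{k,\alpha}_\delta&&(k\geq-1,\ 0<\delta<2m),\\
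H^{k+2}_\gamma&\longrightarrow H^k_\gamma&&(k\in\mathbb Z,\ |\gamma|<m),
\end{aligned}
\end{equation}
and their inverses are given by the Green kernels in all cases. This is standard (cf. \cite{Biq}). The first line follows from Schauder theory and the barrier inequality $\Box_0(1+x)^{-l}\leq-l(m-l)(1+x)^{-l}$. The case $k=-1$ reduces to $k=0$ by solving on unit balls and using a partition of unity. The second line holds because the spectrum of $-\Delta_{g_0}$ starts at $m^2$.

\subsection{The exceptional divisor.}

Let $(M,g,J)$ be asymptotically complex hyperbolic.

\begin{lem}\label{modif}
The chart extends to a proper holomorphic map $z:M\to\bb$, which is biholomorphic over the complement of a finite set. Two charts differ by an element of $PU(m,1)$.
\end{lem}

\begin{proof}
$M$ has an exhaustion function which is strictly plurisubharmonic near infinity. By \cite{Gra}, its Remmert reduction $M\to Y$ is a modification of a normal Stein space at finitely many points. The chart extends to $Y$ by Hartogs' theorem. By the maximum principle, it gives a proper map $Y\to\bb$. This map is finite because $Y$ is Stein, and points near $\partial\bb$ have a single preimage. It is therefore an isomorphism. Finally, $Y$ does not depend on the chart.
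\end{proof}

We pull back objects from $\bb$ to $M$ without changing notation. The support of the Jacobian divisor $D=\sum n_jD_j$ is the exceptional set of $z$. The closed positive current $z_*\omega$ has a plurisubharmonic potential $\Phi=\Phi_0+\vp$ on $\bb$. On $M$, the support theorem gives
\begin{equation}\label{Gamma}
dd^c\Phi=\omega+[\Gamma],\qquad\Gamma=\sum\gamma_jD_j,\quad\gamma_j\geq0.
\end{equation}
Thus $[\omega]=-[\Gamma]$ and $b^m=\int_\Gamma\omega^{m-1}$. If $D\neq0$, then $\omega$ is not exact, so $\Gamma\neq0$ and $b>0$. We put $V=\int_D\omega^{m-1}$, so that $\kappa V=\pi\sum n_j\vol(D_j)$.

\begin{lem}\label{lct}
If $D\neq0$, then $D\geq\frac{m-1}b\,\Gamma$. In particular $V\geq(m-1)b^{m-1}$, and equality implies that $M$ is the blow-up of $\bb$ at one point.
\end{lem}

\begin{proof}
Near a general point of $D_j=\{w_1=0\}$, write $z-z(D_j)=w_1^lG(w)$ with $G\neq0$ and $l\geq1$. The Jacobian is
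$$
w_1^{lm-1}\big(l\det(G,\partial_2G,\dots,\partial_mG)+O(w_1)\big).
$$
Hence $n_j\geq m-1$. If equality holds, then $l=1$ and $[G]:D_j\dashrightarrow\cx P^{m-1}$ is dominant. In that case the order of vanishing along $D_j$ is the order of vanishing at the point $z(D_j)$.

By \cite{dFEM}, an ideal of finite colength in $\mathcal O_{\cx^m,0}$ satisfies $e\cdot\mathrm{lct}^m\geq m^m$, where $e$ is its Samuel multiplicity and $\mathrm{lct}$ its log canonical threshold. Let $\Gamma'=\sum\gamma_j'D_j$ be close to $\Gamma$, with positive rational coefficients. By \eqref{Gamma}, $-\Gamma'$ is positive near $D$, hence relatively ample. For $k$ large and divisible, the ideal $z_*\mathcal O(-k\Gamma')$ generates $\mathcal O(-k\Gamma')$, so its multiplicities add up to $-(-k\Gamma')^m$. Its threshold at $z(D_j)$ is at most $(n_j+1)/(k\gamma'_j)$. Letting $\Gamma'\to\Gamma$, we get $n_j+1\geq m\gamma_j/b$. Therefore
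$$
n_j\geq\frac{m-1}m\,(n_j+1)\geq\frac{m-1}b\,\gamma_j.
$$

If $V=(m-1)b^{m-1}$, then $n_j=m-1$ and $\gamma_j=b$ for all $j$. With $E=\sum D_j$, the positive integers $D_j\cdot(-E)^{m-1}$ add up to $1$, so $E$ is irreducible. By the first paragraph, $z_*\mathcal O(-kE)$ is the $k$th power of the maximal ideal of the point $z(E)$. As $-E$ is relatively ample, $M$ is the blow-up of this point.
\end{proof}

\section{The mass as a measure.}

In this section we assume $\sigma\geq0$. We fix $r_0\geq1$ with $D\subset\{r<r_0\}$.

\subsection{The volume ratio.}

On $M\setminus D$, let $e^{\ell_1},\dots,e^{\ell_m}$ be the eigenvalues of $\omega$ relative to $\omega_0$, and set
$$
h=\omega-\omega_0,\qquad t=\sum(e^{\ell_i}-1),\qquad f=\sum\ell_i,\qquad q=\sum(e^{-\ell_i}-1+\ell_i).
$$
Then $t=\frac12\tr(g-g_0)\geq f$. The function $q$ is non-negative, vanishes only where $h$ does, and is comparable to $|h|^2$ near infinity. The $\omega$-trace of $dd^cf=-\ric\omega-(m+1)\omega_0$ reads
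\begin{equation}\label{schwarz}
\Box f=(m+1)(m-\tr_\omega\omega_0)-\sigma=(m+1)(f-q)-\sigma.
\end{equation}

\begin{lem}\label{positive}
We have $t\geq f\geq0$. If $M$ is not $\cx H^m$, there is $c>0$ such that $t\geq c\,x^{-m-1}$ near infinity and $\sup_{S_R}|h|\geq c\,e^{-2mR}$ for large $R$.
\end{lem}

\begin{proof}
The function $f$ tends to $+\infty$ along $D$ and to $0$ at infinity, and $(\Box-m-1)f\leq0$. By the maximum principle, either $f>0$ or $f\equiv0$. In the second case $D=0$ and $q=0$, so $z$ is an isometry.

Assume $f>0$. For $0<\eta<\min(1,a/2)$, we have
$$
(\Box-m-1)x^{-l}=(l+1)(l-m-1)\,x^{-l}+o(x^{-l-\eta}).
$$
So $x^{-m-1}+x^{-m-1-\eta}$ is a subsolution near infinity, and a small multiple of it lies below $f$.

Let $\bar\vp(x)$ be the $U(m)$-average of $\vp$. Green's formula gives, at $r=R$,
$$
\int_{r\leq R}t\,\omega_0^m\leq m\,x^m(1+x)\bar\vp'(x).
$$
On the complex tangent spaces of $S_R$, the average $dd^c\bar\vp$ of $h$ equals $(1+x)\bar\vp'\omega_0$. So the right-hand side is at most $Cx^m\sup_{S_R}|h|$, while the left-hand side is positive and increasing.
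\end{proof}

\begin{lem}\label{integrable}
If the mass is finite, then $\int_{r\geq r_0}e^{2r}(\sigma+|h|^2)\,\omega_0^m<\infty$.
\end{lem}

\begin{proof}
For $v=(\chi_R-\chi_{r_0})u_0$, equation \eqref{schwarz} yields
$$
\int v\,(\sigma+(m+1)q)\,\omega^m=-\int f\,(\Box-m-1)v\ \omega^m.
$$
The function $(\Box-m-1)v$ is $O(e^{2r})$ on $\ann_{r_0}\cup\ann_R$. Elsewhere it is $O(e^{(2-a)r})$, because $Lu_0=0$. Since $0\leq f\leq t$ and the mass is finite, the right-hand side is at most $C+C\sum_ke^{-ak}$. Let $R\to\infty$.
\end{proof}

\subsection{The mass integrals.}

Since $h$ is a closed $(1,1)$-form, $\Div g=-dt$. So \eqref{massdef} becomes
\begin{equation}\label{wronsk}
\mu_R(u)=\frac14\int_{S_R}*(t\,du-u\,dt)=\kappa\,x^m(1+x)\int(t\,\partial_xu-u\,\partial_xt)\,d\theta.
\end{equation}
The first equality in \eqref{schwarz} can be rewritten as
\begin{equation}\label{linear}
\sigma\,\omega^m=-(Lt)\,\omega_0^m+Q_0(h)+dd^cQ_1(h),
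\end{equation}
where
$$
Q_0=m(m+1)\,h\wedge(\omega^{m-1}-\omega_0^{m-1}),\qquad Q_1=m\,(t\,\omega_0^{m-1}-f\,\omega^{m-1}).
$$
These are smooth pointwise functions of $h$, vanishing to second order at $h=0$. Hence, for $v$ compactly supported in $\{r\geq r_0\}$, the quantity
\begin{equation}\label{weak}
I(\omega,v):=\int v\,\sigma\,\omega^m+\int t\,Lv\ \omega_0^m-\int\big(v\,Q_0(h)+dd^cv\wedge Q_1(h)\big)
\end{equation}
is zero.

\begin{prop}\label{measure}
If the mass is not finite, then $\limsup\mu_R(u_0)=+\infty$. If it is finite, the measures $(m+2)\kappa\,x^{m+1}t(R,\theta)\,d\theta$ converge weakly, in the mean, to a measure $\nu_g\geq0$. In that case $\mu_R(u)\to\int\hat u\,d\nu_g$ in the mean for $u\in\nn$, and
\begin{equation}\label{bulk}
\frac m\kappa\,\mu_g(u)=I\big(\omega,(1-\chi_{r_0})u\big)\qquad(u\in\nn_0).
\end{equation}
\end{prop}

\begin{proof}
Let $\bar t=\int t\,d\theta$. If $\mu_R(u_0)$ is bounded above, \eqref{wronsk} gives $-\partial_x(\bar t/u_0)\leq Cx^{-m-3}$. Integrating from infinity, we get $\bar t\leq Cx^{-m-1}$, so the mass is finite.

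Assume now that it is finite. In particular, $t$ is integrable near infinity. For $\phi\in C^\infty(\sph^{2m-1})$ and $\eta\in C^\infty_c(\rl)$, set
$$
T(r)=x^{m+1}\int t\,\phi\,d\theta,\qquad T_\eta(R)=\int T(r)\,\eta(r-R)\,dr.
$$
The function $T_\eta$ and its derivatives are bounded. For $v=\eta(r-R)\,x\,\phi$, we have
$$
4Lv=x\phi\,\big(\eta''+(2m+4)\eta'\big)+O(1).
$$
Moreover $\omega_0^m=2m\,x^m(1+O(e^{-2r}))\,dr\,d\theta$. So $I(\omega,v)=0$ implies
$$
|T_\eta''-(2m+4)T_\eta'|(R)\leq C\int_{|r-R|\leq C}\big(e^{2r}(\sigma+|h|^2)+t\big)\,\omega_0^m.
$$
By Lemma \ref{integrable}, this is integrable in $R$. Since $T_\eta'$ is bounded,
$$
T_\eta'(R)=-\int_R^\infty e^{(2m+4)(R-\rho)}\big(T_\eta''-(2m+4)T_\eta'\big)(\rho)\,d\rho.
$$
Thus $T_\eta'$ is integrable and tends to $0$. It follows that $T_\eta$ has a limit, which vanishes when $\eta$ is the derivative of a test function. In other words, $T$ converges in the mean. As $t\geq0$, its limit is a non-negative linear functional of $\phi$, and this defines $\nu_g$.

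If $u\in\nn$, then $u-x\hat u$ is bounded together with its $r$-derivatives. Taking $\phi=\hat u$, we see from \eqref{wronsk} that $\mu_R(u)-\kappa\big((m+2)T-\frac12T'\big)$ tends to $0$ in the mean. This gives the limit of $\mu_R(u)$.

Finally, for $u\in\nn_0$, an integration by parts shows that
$$
\int t\,L\big((1-\chi_R)u\big)\,\omega_0^m=-\frac m\kappa\int\chi'(r-R)\,\mu_r(u)\,dr\longrightarrow\frac m\kappa\,\mu_g(u).
$$
The other terms of $I(\omega,(1-\chi_R)u)$ tend to $0$ by Lemma \ref{integrable}. Since $I(\omega,(1-\chi_R)u)$ does not depend on $R$, we obtain \eqref{bulk}.
\end{proof}

In \eqref{bulk}, $\chi_{r_0}$ may be replaced by any cut-off function equal to $1$ on a large compact set. So $\mu_g|_{\nn_0}$ does not depend on the choice of the origin. Neither does the finiteness of the mass, and constants have mass zero. By Lemma \ref{modif}, a change of chart therefore only moves $\mu_g$ in its $PU(m,1)$-orbit.

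\subsection{A decaying potential.}

\begin{lem}\label{potential}
If the mass is finite, $\Phi$ can be chosen so that $\vp\in C^{3,\alpha}_\delta\cap H^2_\gamma$ near infinity, for all $0<\delta<\min(a,2m)$ and $0\leq\gamma<\min(1+\frac a2,m)$. In particular, $\gamma=1$ is allowed.
\end{lem}

\begin{proof}
Start with any potential and let $\vp^e=(1-\chi_{r_0})\vp$. Near infinity, $\Box_0\vp^e=t$ and $t^2\leq Ce^{-ar}t$. Hence $\Box_0\vp^e\in C^{1,\alpha}_\delta\cap H^0_\gamma$. By \eqref{iso}, there is a $g_0$-harmonic function $v$ with $\vp^e-v\in C^{3,\alpha}_\delta\cap H^2_\gamma$. By Lemma \ref{integrable}, $dd^cv\in H^0_1$. It suffices to show that $v$ is pluriharmonic.

Projection on a $U(m)$-isotypic component preserves both properties of $v$. By \cite{Fol}, we may thus assume that $v=G(|z|^2)Y(z)$, where $Y\neq0$ is a Euclidean harmonic polynomial of bidegree $(k,l)$ and $G={}_2F_1(k,l;k+l+m;\cdot)$. If $kl=0$, then $G=1$ and $v$ is pluriharmonic.

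Suppose $kl\neq0$. Then $G\geq1$, $G'\geq0$, and $Y$ is not a CR function on the sphere. For a $(1,0)$-vector $W$ tangent to $S_r$, of Euclidean length one,
$$
\partial\bar\partial v(Z,\bar W)=\bar W(Zv)=(kG+|z|^2G')\,\bar WY.
$$
Since $|Z|\leq Ce^{2r}$ and $|W|\leq Ce^r$, we get $\int|dd^cv|^2\,d\theta\geq c\,e^{-6r}$. As $2+2m-6\geq0$, this contradicts $dd^cv\in H^0_1$.
\end{proof}

\begin{lem}\label{truelimit}
If the mass is finite and $a>m+\frac12$, then $\mu_R(u)$ converges for all $u\in\nn$.
\end{lem}

\begin{proof}
Let $N(R)=\|h\|_{L^2(S_R)}$ and $\eps_R=e^{(m-a)R}$. Multiply \eqref{linear} by $u$ and integrate by parts over $\{r_0\leq r\leq R\}$. The interior integrals converge, by Lemma \ref{integrable} and because $Lu$ is constant. The boundary term coming from $Q_1$ is $O(e^{2R}\eps_RN(R))$, and we must show that it tends to $0$.

On $[R,R+1]$, the function $N$ and its Lipschitz constant are $O(\eps_R)$. By Lemma \ref{potential}, for every $\gamma<2$,
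$$
N(R)^3\leq C\eps_R\int_R^{R+1}N^2\leq C\eps_R\,e^{-2\gamma R}.
$$
The boundary term is therefore $O\big(\exp[(2-\frac23\gamma-\frac43(a-m))R]\big)$. The exponent is negative when $\gamma$ is close to $2$.
\end{proof}

Together with Lemma \ref{positive} and Proposition \ref{measure}, this proves Theorem \ref{thmA}.

\section{A substitute for the moment map.}

In this section there is no assumption on the scalar curvature. Our goal is the following statement.

\begin{prop}\label{key}
There are constants $\eps_0,C_0>0$, depending only on $m$, with the following property. Let $r_0\geq1$ satisfy $D\subset\{r<r_0\}$, let $R$ be large enough in terms of $r_0$, and let $0<\eps\leq\eps_0$. Assume that the potential $\Phi_0+\vp$ of $\omega$ satisfies
$$
\|\vp\|_{C^2(r\geq r_0)}\leq\eps_0,\qquad\|\vp\|_{C^2(r\geq R-3)}\leq\frac\eps2,\qquad\vp=0\ \text{ for }r\geq R+1.
$$
Then there is a bounded measurable function $y\geq0$ on $\{r\leq R+1\}$ such that
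$$
y\leq\sinh^2(r_0+1)\ \text{ on }\{r\leq r_0\},\qquad|y-x|\leq C_0\,\eps\,e^{2R}\ \text{ on }\ann_R,
$$
and
$$
\int_{r\leq R+1}y\,\sigma\,\omega^m\leq-m\big((m-2)b^m+mb^{m+1}\big).
$$
\end{prop}

\subsection{The compactification.}

Choose a smooth radial K\"ahler potential $\Lambda$ on $\cx^m$, equal to $\Phi_0$ for $r\leq R+3$ and to $\lambda\log(1+|z|^2)+\mathrm{const}$ for large $|z|$. Any $\lambda>\sinh^2(R+3)$ will do. Its moment map $y_\Lambda=Z\Lambda$ takes values in $[0,\lambda]$, and $\Theta(\lambda)=0$, $\Theta'(\lambda)=-1$. By \eqref{radial},
\begin{equation}\label{cap}
\int_{\cx^m}y_\Lambda\,\sigma(dd^c\Lambda)\,(dd^c\Lambda)^m=m\big(\lambda P'(\lambda)-P(\lambda)\big)=m^2(\lambda^m+\lambda^{m+1}).
\end{equation}

Let $X$ be obtained from $\cx P^m$ by replacing $\bb$ with $M$, and let $\Sigma\subset X$ be the hyperplane at infinity. We put $r=+\infty$ on $X\setminus M$ and extend the potential by $\Phi=\Lambda+\vp$. This changes $\omega$ only for $r>R+3$, and turns it into a K\"ahler form on $X$ with
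$$
dd^c\Phi=\omega+[\Gamma]-\lambda[\Sigma],\qquad\int_X\omega^m=\lambda^m-b^m.
$$

For a smooth function $v$ with $\omega_v=\omega+dd^cv>0$ and a cycle $Y$ of dimension $d$, consider the Monge--Amp\`ere energy
$$
E_Y(v)=\frac1{d+1}\sum_{j=0}^d\int_Yv\,\omega_v^j\wedge\omega^{d-j}.
$$
Its differential is $\dot v\mapsto\int_Y\dot v\,\omega_v^d$. So for effective $Y$, it is monotone and extends continuously to uniform limits of such potentials. Moreover, $E_X$ is concave. With $|dz|^2$ the Lebesgue measure, define
$$
\kk(v)=\int_X\log\Big(\frac{\omega_v^m}{|dz|^2}\Big)\omega_v^m+mE_D(v)-m(m+1)\big(E_\Sigma(v)+E_X(v)\big).
$$
The Poincar\'e--Lelong formula gives
$$
dd^c\log(\omega_v^m/|dz|^2)=-\ric\omega_v-[D]+(m+1)[\Sigma],
$$
so the differential of $\kk$ is $\dot v\mapsto-\int_X\dot v\,\sigma(\omega_v)\,\omega_v^m$. Thus $\kk$ is Mabuchi's K-energy, up to a constant and a multiple of $E_X$. Comparing differentials, we also find
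\begin{equation}\label{recursion}
(m+1)E_X(v)=\int_X(v+\Phi)\,\omega_v^m+m\lambda E_\Sigma(v)-mE_\Gamma(v)+\mathrm{const}.
\end{equation}

We will use two known results on the compact K\"ahler manifold $(X,\omega)$.

\smallskip
\emph{Envelopes} \cite[Theorem 1.1 and (1.1)]{Tos}. If $\phi$ is smooth, the largest $\omega$-plurisubharmonic function $v\leq\phi$ is $C^{1,1}$, and $\omega_v^m=\mathbf 1_{\{v=\phi\}}\,\omega_\phi^m$.

\smallskip
\emph{Geodesics} \cite{Che1}, \cite[Theorem 1.1 and Lemma 3.5]{BB}. Let $v$ be a smooth K\"ahler potential and $s>0$. Write $\tau=-\log|\zeta|^2$ on the annulus $\{0\leq\tau\leq s\}\subset\cx$. On the product of $X$ with this annulus, there is a largest $\omega$-plurisubharmonic function with boundary values at most $0$ for $\tau=0$ and at most $v$ for $\tau=s$. It is $C^1$ up to the boundary, attains these values, and is a convex function $w_\tau$ of $\tau$. Along this weak geodesic, $E_X$ is affine and the K-energy is convex, with initial slope at least its formal derivative. In our notation,
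\begin{equation}\label{slope}
\kk(v)-\kk(0)\geq-s\int_X\dot w_0\,\sigma\,\omega^m.
\end{equation}

\subsection{The energy of dilated envelopes.}

For $s\geq0$, let $\Lambda_s(z)=\Lambda(e^{-s/2}z)$, and let $v_s$ be the largest $\omega$-plurisubharmonic function below $\Lambda_s-\Phi$. This obstacle is smooth on $X\setminus\Gamma$ and tends to $+\infty$ along $\Gamma$. The competitors are uniformly bounded above, so we can truncate it to a smooth function without changing the envelope or the contact set $K_s$. Hence $v_s$ is $C^{1,1}$ and
\begin{equation}\label{contact}
\omega_{v_s}^m=\mathbf 1_{K_s}(dd^c\Lambda_s)^m.
\end{equation}
By mollifying $(1-\eta)v_s$ and letting $\eta\to0$, we approximate $v_s$ uniformly by smooth K\"ahler potentials whose Hessians converge boundedly almost everywhere. Every term in $\kk$ and in \eqref{recursion} passes to this limit. Until the end of the section, $O(\cdot)$ refers to $s\to\infty$ with all other data fixed.

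\begin{lem}\label{energy}
$\kk(v_s)\leq\big[m^2(\lambda^m+\lambda^{m+1})-m\big((m-2)b^m+mb^{m+1}\big)\big]s+O(1)$.
\end{lem}

\begin{proof}
The measure \eqref{contact} has mass $\lambda^m-b^m$. Its image under $z\mapsto e^{-s/2}z$ is at most $(dd^c\Lambda)^m$. Both $\Lambda$ and $\log((dd^c\Lambda)^m/|dz|^2)$ are integrable for the latter measure. Therefore
$$
\int_X\log\Big(\frac{\omega_{v_s}^m}{|dz|^2}\Big)\omega_{v_s}^m=-m(\lambda^m-b^m)s+O(1),\qquad\int_X(v_s+\Phi)\,\omega_{v_s}^m=O(1).
$$
From $\Lambda-\lambda s\leq\Lambda_s\leq\Lambda$, we get $-\lambda s-\sup\vp\leq v_s\leq v_0$. On $\Sigma$ the obstacle equals $-\lambda s$, so
$$
E_\Sigma(v_s)=-\lambda^ms+O(1).
$$

We next bound $E_X(v_s)$ from below. We have $\partial_s\Lambda_s=-y_\Lambda(e^{-s/2}z)$, and $\partial_s^2\Lambda_s$ is uniformly bounded. For $s'<s$, concavity and \eqref{contact} give
\begin{align*}
E_X(v_s)-E_X(v_{s'})&\geq\int_X(v_s-v_{s'})\,\omega_{v_s}^m\geq\int_{K_s}(\Lambda_s-\Lambda_{s'})(dd^c\Lambda_s)^m\\
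&\geq-(s-s')\int_{K_s}y_\Lambda(e^{-s/2}z)\,(dd^c\Lambda_s)^m-C(s-s')^2.
\end{align*}
Among sets of $(dd^c\Lambda)^m$-measure $\lambda^m-b^m$, the integral of $y_\Lambda$ is largest on $\{y_\Lambda\geq b\}$, where it equals $\int_b^\lambda y\,d(y^m)$. Summing over finer and finer subdivisions of $[0,s]$, we obtain
$$
E_X(v_s)\geq-\frac m{m+1}(\lambda^{m+1}-b^{m+1})s+O(1).
$$

Inserting these estimates in \eqref{recursion} gives $E_\Gamma(v_s)\leq-b^{m+1}s+O(1)$. Since $v_s\leq v_0$, each $E_{D_j}(v_s)$ is bounded above. Lemma \ref{lct} then yields
$$
E_D(v_s)\leq-(m-1)b^ms+O(1),
$$
which is trivially true if $D=0$. Altogether, up to $O(1)$, $\kk(v_s)$ is at most $s$ times
$$
-m(\lambda^m-b^m)-m(m-1)b^m+m(m+1)\lambda^m+m^2(\lambda^{m+1}-b^{m+1}).
$$
This is the announced coefficient.
\end{proof}

\subsection{The initial velocity.}

Choose a smooth K\"ahler potential $\tilde v_s$ with $|\tilde v_s-v_s|\leq1$ and $\kk(\tilde v_s)\leq\kk(v_s)+1$. Let $(w_\tau)_{0\leq\tau\leq s}$ be the weak geodesic from $0$ to $\tilde v_s$, and set $y_s=-\dot w_0$. Convexity and comparison with $\frac\tau s\inf\tilde v_s$ give
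\begin{equation}\label{rough}
-O(1/s)\leq y_s\leq\lambda+O(1/s).
\end{equation}
In the next two proofs, $C$ depends only on $m$. The generator $\partial_\vartheta$ of the rotations $z\mapsto e^{i\vartheta}z$ and its covariant derivative have norm at most $Ce^{2r}$. So on $\{r\geq R-3\}$,
\begin{equation}\label{angular}
|Z\vp|+|\nabla\partial_\vartheta\vp|\leq C\eps e^{2R},\qquad|\partial^2_\vartheta\vp|\leq C\eps e^{4R}.
\end{equation}

\begin{lem}\label{below}
On $\{r\geq R\}$, we have $y_s\geq y_\Lambda-C\eps e^{2R}-O(1/s)$. The middle term can be omitted on $\{r\geq R+1\}$.
\end{lem}

\begin{proof}
Fix $p\in\cx^m$ with $r(p)\geq R$. The function $\zeta\mapsto(\Phi+w_\tau)(p/\zeta)-\Lambda(p)$ is subharmonic on the annulus. It equals $\vp(\bar\zeta p)$ for $\tau=0$ and is at most $1$ for $\tau=s$. Let $\mathcal P$ be the harmonic extension of $\vp(\bar\zeta p)$ to the unit disc. Taking $\eps_0\leq1$, our function is at most $\mathcal P+2\tau/s$, with equality at $\zeta=1$. Differentiating along $\zeta=e^{-\tau/2}$ at $\tau=0$, we find
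$$
\pre Z\Phi(p)-y_s(p)\leq\partial_\tau\mathcal P(1)+2/s.
$$
By Poisson's formula and \eqref{angular},
\begin{align*}
|\partial_\tau\mathcal P(1)|&\leq C\int_0^\pi\frac{|\vp(e^{i\vartheta}p)+\vp(e^{-i\vartheta}p)-2\vp(p)|}{\vartheta^2}\,d\vartheta\\
&\leq C\eps\int_0^\pi\min(e^{4R},\vartheta^{-2})\,d\vartheta\leq C\eps e^{2R}.
\end{align*}
Finally $Z\Phi=y_\Lambda+Z\vp$, and both $Z\vp$ and $\mathcal P$ vanish if $r(p)\geq R+1$.
\end{proof}

\begin{lem}\label{above}
On $\{r\geq R\}$, we have $y_s\leq y_\Lambda+C\eps e^{2R}+O(1/s)$. The middle term can be omitted on $\{r\geq R+2\}$. On $\{r\leq r_0\}$, we have $y_s\leq c+O(1/s)$, where $c=\sinh^2(r_0+1)$.
\end{lem}

\begin{proof}
We build a subsolution of the geodesic problem from two pieces. Let $\Pi_\rho=\sinh^2(\rho)\log|z|^2+\mathrm{const}$ be tangent to $\Lambda$ along $S_\rho$. Since $\Lambda$ is convex in $\log|z|^2$, we have $\Pi_\rho\leq\Lambda$. Write $\zeta=e^{-\tau/2+i\vartheta}$ and $p=\zeta z$.

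\emph{The inner piece.} Let $\psi=\Phi_0+\chi_{r_0}\vp-\eps_0(1-\chi_{r_0})$ for $r\leq r_0+1$, and $\psi=\Pi_{r_0+1}-\eps_0$ elsewhere. If $\eps_0$ is small, $\psi$ is plurisubharmonic. Moreover $\psi\leq\Phi$, with equality on $\{r\leq r_0\}$. Set
$$
W_1=\psi(z)-c\tau.
$$

\emph{The outer piece.} Let $\Lambda^\flat$ equal $\Pi_{R-2}$ for $r\leq R-2$ and $\Lambda$ elsewhere. It is plurisubharmonic. With $\xi=\chi_{R+1}-\chi_{R-1}$ and $N=C_1e^{2R}$, set
$$
W_2=\Lambda^\flat(p)+U,\qquad U=-\eps\,\chi_{R+1}(p)^2+\xi(p)^2\big(\eps+\vp(e^{-i\vartheta}p)\big)e^{-N\tau}.
$$
We check that $W_2$ is plurisubharmonic, using the holomorphic coordinates $p$ and $\varsigma=\log\zeta$. Outside $\{R-1\leq r(p)\leq R+2\}$, the function $U$ is locally constant. Inside this region, $\Lambda^\flat=\Phi_0$. We have $\partial_\varsigma\partial_{\bar\varsigma}=\partial_\tau^2+\frac14\partial_\vartheta^2$ and $\eps+\vp\geq\eps/2$. So if $C_1$ is large in terms of $m$, \eqref{angular} gives
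$$
U_{\varsigma\bar\varsigma}\geq\tfrac14\eps\,\xi^2N^2e^{-N\tau},\qquad|\bar\partial_pU_\varsigma|\leq C\eps\,\xi Ne^{-N\tau},\qquad dd^c_pW_2\geq(1-C\eps)\,\omega_0.
$$
The complex Hessian is therefore non-negative when $\eps_0$ is small.

At $\tau=0$, we have $W_2=\Phi$ for $r\geq R$ and $W_2\leq\Phi$ for $R-3\leq r\leq R$. The latter inequality also holds for $r_0\leq r\leq R-3$. Indeed, the minimum of $\Lambda-\Pi_{R-2}$ on this region is attained on $S_{R-3}$, and tends to $e^2-3>1$ as $R\to\infty$.

\emph{Patching.} On $\{r(p)=r_0\}$, we have $|z|\geq|p|$, so $W_1\geq c\log|p|^2-C(r_0)$. On the same set, $W_2=\Pi_{R-2}(p)-\eps$ tends to $-\infty$ as $R\to\infty$. For $R$ large in terms of $r_0$, we thus obtain a plurisubharmonic function by setting
$$
W=W_1\ \text{ where }r(p)\leq r_0,\qquad W=\max(W_1,W_2)\ \text{ where }r(p)\geq r_0.
$$
The difference $W-\Phi$ equals $-c\tau$ near $D$ and $\Lambda(\zeta z)-\Lambda(z)$ near $\Sigma$. So it is continuous and $\omega$-plurisubharmonic on the product of $X$ with the annulus. It is non-positive for $\tau=0$.

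Since $\psi\leq c\log^+|z|^2+O(1)$ and $c<\lambda$, we have $W\leq\Lambda(p)+O(1)$. By the definition of $v_s$, this gives $W-\Phi\leq\tilde v_s+O(1)$ for $\tau=s$. The maximality of the geodesic now implies
$$
w_\tau\geq W-\Phi-O(1)\,\tau/s.
$$
We differentiate at $\tau=0$, at points where $W_1$ or $W_2$ equals $\Phi$. On $\{r\leq r_0\}$, we have $\partial_\tau W_1=-c$. On $\{r\geq R\}$, we have, at fixed $z$,
$$
\partial_\tau W_2=-\pre Z\Phi-N\xi^2(\eps+\vp).
$$
The three bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By \eqref{rough}, $y_s$ has a weak-$*$ limit $y\geq0$ in $L^\infty(X)$ along some sequence $s\to\infty$. By Lemmas \ref{below} and \ref{above}, $y$ satisfies the required pointwise bounds, and $y=y_\Lambda$ on $\{r\geq R+2\}$. Inequality \eqref{slope} and Lemma \ref{energy} give
$$
\int_Xy\,\sigma\,\omega^m\leq m^2(\lambda^m+\lambda^{m+1})-m\big((m-2)b^m+mb^{m+1}\big).
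$$
We have $\omega=dd^c\Lambda$ for $r\geq R+1$, and $\sigma(dd^c\Lambda)=0$ for $r\leq R+3$. So the contribution of $\{r\geq R+1\}$ to the left-hand side is exactly \eqref{cap}, and the terms in $\lambda$ cancel.
\end{proof}

\section{The Penrose inequality.}

We now assume that $\sigma\geq0$ and that the mass is finite. The potential is that of Lemma \ref{potential}.

\subsection{The approximation.}

As in the density arguments of Schoen and Yau, we first make the scalar curvature constant near infinity, because this improves the decay. For a small function $\psi$ on $\bb$, let $\mathcal S(\psi)$ be the density of $\sigma(\omega')\,\omega'^m$ with respect to $\omega_0^m$, where $\omega'=\omega_0+dd^c\psi$. By \eqref{linear},
\begin{equation}\label{S}
\mathcal S(\psi)=-L\Box_0\psi+\mathcal Q(\psi),\qquad\mathcal Q(\psi)\,\omega_0^m=Q_0(dd^c\psi)+dd^cQ_1(dd^c\psi).
\end{equation}
For $0<\delta<2m$, this defines a smooth map from a neighbourhood of $0$ in $C^{3,\alpha}_\delta$ to $C^{-1,\alpha}_\delta$. By \eqref{iso}, it is a diffeomorphism near $0$. Prescribing $\mathcal S(\psi)$ amounts to the system
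\begin{equation}\label{system}
\omega'^m=e^{F+(m+1)\psi}\omega_0^m,\qquad-m\,d(d^cF\wedge\omega'^{m-1})=\mathcal S(\psi)\,\omega_0^m.
\end{equation}
Schauder theory, applied to the two equations in turn, shows that $\psi$ is smooth where $\mathcal S(\psi)$ is, with local estimates.

\begin{lem}\label{decay}
Suppose that, near infinity, $\psi\in C^{3,\alpha}_\delta$ for some $\delta>0$ and $\mathcal S(\psi)=0$. Then $\psi\in C^{k,\alpha}_\beta$ near infinity, for all $k$ and all $\beta<2m$.
\end{lem}

\begin{proof}
After cutting off $\psi$, equation \eqref{S} gives $L\Box_0\psi\in C^{-1,\alpha}_{2\delta}$. By \eqref{iso}, $\psi\in C^{3,\alpha}_\beta$ for all $\beta<\min(2\delta,2m)$. We iterate this. Higher derivatives are controlled by Schauder estimates for \eqref{system} on unit balls.
\end{proof}

\begin{lem}\label{approx}
There are a radius $r_0$, radii $R_k\to\infty$, and K\"ahler forms $\omega_k$ on $M$ with potentials $\Phi_0+\vp_k$, such that the following holds, with $\sigma_k=\sigma(\omega_k)$.
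\begin{enumerate}
\item[(i)] $\vp_k-\vp$ vanishes near $D$, and tends to $0$ in $C^\infty_{loc}$ and in $H^2_1$.
\item[(ii)] $\|\vp_k\|_{C^2(r\geq r_0)}\leq\eps_0$, $\ \|\vp_k\|_{C^4(r\geq R_k-3)}\leq\frac12e^{-(m+\frac32)R_k}$, and $\vp_k=0$ for $r\geq R_k+1$.
\item[(iii)] $\sigma_k\,\omega_k^m=\chi_k\,\sigma\,\omega^m$ on $\{r_0\leq r\leq R_k\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $0<\delta<\min(a,2m)$ and let $\vp^e=(1-\chi_{r_0-2})\vp$. Since $\vp$ decays at a rate better than $\delta$, the norm of $\vp^e$ in $C^{3,\alpha}_\delta$ is as small as we wish for large $r_0$. For the same reason, $\chi_k\mathcal S(\vp^e)\to\mathcal S(\vp^e)$ in $C^{-1,\alpha}_\delta$. So for large $k$ we can solve
$$
\mathcal S(\psi_k)=\chi_k\,\mathcal S(\vp^e),\qquad\psi_k\to\vp^e\ \text{ in }C^{3,\alpha}_\delta.
$$
The functions $\psi_k$ are smooth and converge in $C^\infty_{loc}$. As $2m>m+\frac32$, Lemma \ref{decay} shows that each of them is $o(e^{-(m+\frac32)r})$ with all its derivatives. In particular $\psi_k\in H^2_1$.

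We also know that $\vp^e\in H^2_1$. Since $Q_0$ and $Q_1$ vanish to second order,
$$
\|\mathcal Q(\psi_k)-\mathcal Q(\vp^e)\|_{H^{-2}_1}\leq C\big(\|\psi_k\|_{C^2}+\|\vp^e\|_{C^2}\big)\|\psi_k-\vp^e\|_{H^2_1}.
$$
By \eqref{iso}, $L\Box_0:H^2_1\to H^{-2}_1$ is an isomorphism. For large $r_0$ the last term can be absorbed, and
$$
\|\psi_k-\vp^e\|_{H^2_1}\leq C\|(1-\chi_k)\,\mathcal S(\vp^e)\|_{H^{-2}_1}\longrightarrow0.
$$
It remains to set $\vp_k=\chi_{R_k}\big(\vp+(1-\chi_{r_0-1})(\psi_k-\vp^e)\big)$, with $R_k$ large enough in terms of $\psi_k$.
\end{proof}

\subsection{The inequality.}

The forms $\omega_k$ have the same invariants $b$ and $V$ as $\omega$. We compare three integrals of $\sigma_k\omega_k^m$ over $\ann_{R_k}$.

First, let $v=(1-\chi_{r_0})u_0$. Since $\omega_k=\omega_0$ near infinity, \eqref{linear} gives $I(\omega_k,v)=0$. By (i), the last two integrals in $I(\omega_k,v)$ converge to those in $I(\omega,v)$: the function $Lv$ has compact support, and $|v|+|dd^cv|\leq Ce^{2r}$. Using (iii) and \eqref{bulk}, we get
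\begin{equation}\label{one}
\int_{\ann_{R_k}}u_0\,\sigma_k\,\omega_k^m\longrightarrow-\frac m\kappa\,\mu_g(u_0).
\end{equation}

Second, the function $F_k=\log(\omega_k^m/\omega_0^m)-(m+1)\vp_k$ has compact support, and
$$
dd^cF_k=-\ric\omega_k-(m+1)\omega_k-[D]-(m+1)[\Gamma].
$$
Integrating against $m\,\omega_k^{m-1}$ gives $\int_M\sigma_k\omega_k^m=-m(V+(m+1)b^m)$. By (i) and (iii),
\begin{equation}\label{two}
\int_{\ann_{R_k}}\sigma_k\,\omega_k^m\longrightarrow-\int_M\sigma\,\omega^m-m\big(V+(m+1)b^m\big).
\end{equation}

Third, apply Proposition \ref{key} to $\omega_k$ with $\eps=e^{-(m+\frac32)R_k}$, and call $y_k$ the resulting function. On $\{r\leq r_0\}$, the $y_k$ are non-negative and uniformly bounded, and $\sigma_k\to\sigma\geq0$ uniformly. On $\{r_0\leq r\leq R_k\}$, we have $y_k\sigma_k\geq0$. On $\ann_{R_k}$, we have $|\sigma_k|\leq C\eps$ by (ii), so
$$
\int_{\ann_{R_k}}|y_k-x|\,|\sigma_k|\,\omega_k^m\leq C\eps^2e^{(2m+2)R_k}=Ce^{-R_k}.
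$$
We conclude that
\begin{equation}\label{three}
\limsup_{k\to\infty}\int_{\ann_{R_k}}x\,\sigma_k\,\omega_k^m\leq-m\big((m-2)b^m+mb^{m+1}\big).
\end{equation}

As $u_0=x+\frac m{m+1}$, formulas \eqref{one}, \eqref{two} and \eqref{three} combine into
$$
\frac{\mu_g(u_0)}\kappa\geq\frac1{m+1}\int_M\sigma\,\omega^m+\frac m{m+1}V+2(m-1)b^m+mb^{m+1}.
$$
Any point $o\in\bb$ can be taken as the origin, and the right-hand side does not depend on this choice. This proves \eqref{penrose1}. Inequality \eqref{penrose2} follows by Lemma \ref{lct}.

\subsection{The equality case.}

Assume that equality holds in \eqref{penrose2}. If $b=0$, then $\mathfrak m(g)=0$. By \eqref{mean}, $\int\hat u_o\,d\theta\geq1$ for all $o$, so Theorem \ref{thmA} shows that $M=\cx H^m$.

Let $b>0$. By \eqref{penrose1} and Lemma \ref{lct}, $\sigma=0$ and $M$ is the blow-up of $\bb$ at a point, which we take as the origin. The symmetry of the metric follows from the classical argument of Lichnerowicz.

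\begin{lem}
The potential $\Phi$ is $U(m)$-invariant.
\end{lem}

\begin{proof}
Let $Y\in\mathfrak u(m)$, seen as a real holomorphic vector field on $M$. Since $\Phi-b\log|z|^2$ is smooth on $M$, so is $\psi=Y\Phi=Y\vp$, and $\mathcal L_Y\omega=dd^c\psi$. The scalar curvature is constant, so $\psi$ lies in the kernel of its linearization. This means $\mathcal D^*\mathcal D\psi=0$, where $\mathcal D=\bar\partial\nabla^{1,0}$.

Fix $\beta\in(m,2m)$. By Lemma \ref{decay}, $\psi\in C^{4,\alpha}_{\beta-2}$ near infinity. By the same lemma, the linearization of $\sigma$ differs there from $-L\Box_0$ by an operator with coefficients in $C^{0,\alpha}_\beta$. Hence $L\Box_0\psi\in C^{0,\alpha}_\beta$ near infinity. As $\beta-2>0$, \eqref{iso} gives $\psi\in C^{4,\alpha}_\beta$.

Since $\beta>m$, we may integrate by parts, and $\mathcal D\psi=0$. So the functions $dz_j(\nabla^{1,0}\psi)$ are holomorphic on $M$. They tend to $0$ at infinity, hence vanish. Thus $\psi$ is constant, and this constant is $0$.
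\end{proof}

The moment map $y=Z\Phi$ now increases from $b$ on the exceptional divisor to $+\infty$ on $\partial\bb$. Since $\omega$ is smooth and positive along the divisor, $\Theta(b)=0$ and $\Theta'(b)=1$. By \eqref{radial}, $P$ is affine, so these two conditions determine $\Theta$. The function $y$ is then determined by
\begin{equation}\label{ode}
\log|z|^2=-\int_y^\infty\frac{d\rho}{\Theta(\rho)}.
\end{equation}
This is the metric $g_b$. The appendix checks that it does achieve equality, which completes the proof of Theorem \ref{thmB}.

\appendix

\section*{Appendix: the metrics of least mass.}

We use Calabi's ansatz in the form of \cite{HS}. For $b>0$, define $\Theta$ by
$$
y^{m-1}\Theta(y)=y^{m+1}+y^m-Ay-B,
$$
where
$$
A=(m+1)b^m+(m-1)b^{m-1},\qquad B=-mb^{m+1}-(m-2)b^m.
$$
Then $\Theta(b)=0$ and $\Theta'(b)=1$. Since $y^{m-1}\Theta$ is convex, $\Theta>0$ on $(b,\infty)$. So \eqref{ode} defines a K\"ahler metric on $\bb\setminus\{0\}$ with $\sigma=0$. It extends to a smooth K\"ahler metric $g_b$ on the blow-up of the origin.

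The model corresponds to $\Theta_0(\rho)=\rho(1+\rho)$, so \eqref{ode} can be written
$$
\int_x^y\frac{d\rho}{\Theta_0}=\int_y^\infty\Big(\frac1\Theta-\frac1{\Theta_0}\Big)d\rho=\frac A{m+1}\,y^{-m-1}+\frac{B-2A}{m+2}\,y^{-m-2}+O(y^{-m-3}).
$$
This leads to the convergent expansion
$$
y-x=\frac A{m+1}\,x^{1-m}-\frac1{m+2}\Big(\frac m{m+1}A-B\Big)x^{-m}+\cdots.
$$
As $y-x=x(1+x)\partial_x\vp$, the metric $g_b$ is asymptotically complex hyperbolic of order $2m$, and
$$
t=x^{1-m}\partial_x\big(x^{m-1}(y-x)\big)=\frac1{m+2}\Big(\frac m{m+1}A-B\Big)x^{-m-1}+\cdots.
$$
By Proposition \ref{measure}, $\nu_{g_b}=\kappa\big(\frac m{m+1}A-B\big)d\theta$. By \eqref{mean}, $\mu_{g_b}(u_o)$ is smallest for $o=0$. Hence $\mathfrak m(g_b)=\kappa\big(\frac m{m+1}A-B\big)$, which is the right-hand side of \eqref{penrose2}.

\begin{rem*}
These expansions show that both exponents in Theorem \ref{thmA}\,(2) are optimal. The cone $\{\hat u\geq0\}$ cannot be enlarged either. Suppose that $\hat u$ is negative somewhere. After adding a constant, we may assume $u\in\nn_0$, and then $u(o)<0$ for some $o\in\bb$. By \eqref{mean}, the metric $g_b$ centred at $o$ has $\mu_{g_b}(u)<0$.
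\end{rem*}

\end{document}
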